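\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\begin{center}
{\Large\textbf{SHARP SEMICLASSICAL BOUNDS \\[.3em] ON THE EXCHANGE ENERGY}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\noindent\textbf{Abstract.} We determine, in every dimension $d\ge2$, the best
constant in the endpoint estimate of the Coulomb exchange integral of a density
matrix by its kinetic energy. Equivalently, we obtain the sharp Lieb--Thirring
inequality of order $3/2$ for nonlocal potentials. We also prove sharp lower bounds
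on exchange integrals. One of them says that a geometric mean of the kinetic energy
and the inverse-square exchange integral dominates the Thomas--Fermi functional with
its exact constant. All the estimates hold in an arbitrary magnetic field.

\section{Introduction}\label{s:intro}

Let $\gamma=\sum_j n_j|u_j\rangle\langle u_j|$ be a density matrix, that is, a
non-negative trace class operator on $L^2(\R^d;\C^q)$, with eigenvalues $n_j>0$ and
orthonormal eigenfunctions $u_j$. The Pauli condition $n_j\le1$ is not imposed unless
we say so. Given a vector potential $A\in L^2_{\rm loc}(\R^d;\R^d)$, put
$\Pi=-i\nabla+A$ and $H^1_A=\{u\in L^2:\Pi u\in L^2\}$. The density, the kinetic
energy and the exchange integrals of $\gamma$ are
$$
\rho_\gamma=\sum_j n_j|u_j|^2,\qquad T_A(\gamma)=\sum_j n_j\|\Pi u_j\|^2,\qquad
X_\lambda(\gamma)=\iint\frac{|\gamma(x,y)|^2}{|x-y|^\lambda}\dd x\dd y,
$$
where $|\gamma(x,y)|$ is the Hilbert--Schmidt norm of a $q\times q$ matrix.
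Throughout we assume that $\gamma\ne0$ and $T_A(\gamma)<\infty$. The quantity
$-\frac12X_1(\gamma)$ is the exchange energy of Hartree--Fock theory.

The standard tools for comparing potential and kinetic energies are the
Lieb--Thirring inequalities \cite{LT76,Fr20},
\begin{equation}\label{LT}
\tr(-\Delta-V)_-^\sigma\le L_{\sigma,d}\int_{\R^d}V_+^{\sigma+d/2}\dd x .
\end{equation}
Laptev and Weidl \cite{LW00} proved that for $\sigma\ge3/2$ the best constant is the
semiclassical one,
\begin{equation}\label{Lcl}
L^{\rm cl}_{\sigma,d}=\int_{\R^d}(1-|p|^2)_+^\sigma\frac{\dd p}{(2\pi)^d}
=\frac{\Gamma(\sigma+1)}{(4\pi)^{d/2}\,\Gamma(\sigma+1+d/2)} .
\end{equation}
The same is conjectured for $\sigma=1$ and $d\ge3$. In dual form the conjecture says
that for $0\le\gamma\le1$
\begin{equation}\label{LTconj}
T_0(\gamma)\ge q^{-2/d}K_d\int_{\R^d}\rho_\gamma^{1+2/d}\dd x,\qquad
K_d=\frac{4\pi d}{d+2}\,\Gamma(1+d/2)^{2/d}.
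\end{equation}
Read and Schulz \cite{RS26} have recently established \eqref{LTconj} with $K_d$
replaced by $(3/4)^{1/d}K_d$.

The exchange energy is not a functional of the density, and the potential which it
generates is an integral operator. It is usually estimated either by the uncertainty
principle for the hydrogen atom, or by the Lieb--Oxford inequality \cite{LO81,LLS22}
followed by a bound of the type \eqref{LTconj}. Both methods lose in the constant.
Dilation and multiplication of $\gamma$ by constants show that an estimate in terms
of the kinetic energy and a Schatten norm must have the form
$X_1(\gamma)\le C\,T_0(\gamma)^{1/2}\|\gamma\|_r^{3/2}$. Sums of many disjoint
translates of a fixed state force $r\le3$. The strongest possible estimate, and the
only one whose two sides both grow linearly with the size of the system, is therefore
\begin{equation}\label{question}
X_1(\gamma)\le C\;T_A(\gamma)^{1/2}\,(\tr\gamma^3)^{1/2}.
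\end{equation}
For $\gamma$ of rank one and $d=3$ this is the Choquard--Pekar problem \cite{Li77},
whose constant is known only numerically \cite{Mi75}. For general density matrices
the best constant has, to our knowledge, not been found in any dimension.

The main purpose of this paper is to find it. It turns out to be semiclassical for
every $d\ge2$, and in three dimensions it equals $2/3$. By duality this gives the
counterpart of the Laptev--Weidl theorem for integral operators $W$, which for $d=3$
reads
$$
\tr(\Pi^2-W)_-^{3/2}\le\frac{\sqrt3}{8}\iint|x-y|\,|W(x,y)|^2\dd x\dd y .
$$
Our second question is how small the exchange integrals can be. Here too we obtain
sharp answers, namely, for $d=3$,
\begin{align}
T_A(\gamma)\,X_1(\gamma)&\ge\frac{16\pi}{3q}
\Big(\int\rho_\gamma^{3/2}\dd x\Big)^2,\label{low1}\\
T_A(\gamma)^{1/3}\,\big(\tfrac32X_2(\gamma)\big)^{2/3}&\ge
q^{-2/3}K_3\int\rho_\gamma^{5/3}\dd x.\label{low2}
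\end{align}
The right-hand side of \eqref{low2} is exactly that of \eqref{LTconj}. We stress
that we do not prove the conjecture \eqref{LTconj}; see Remark~\ref{r:LT}.

The proofs rest on one observation. An exchange integral is the mean squared
Hilbert--Schmidt norm of the restrictions of $\gamma$ to affine subspaces. The
theorem of \cite{LW00} applied \emph{across} these sections gives upper bounds, and
applied \emph{inside} them it gives lower bounds. The underlying integral-geometric
identity is a case of the Blaschke--Petkantschin formula \cite[Sec.~7.2]{SW08}.
Averaging one-dimensional estimates over directions also appears in the bilinear
virial identities of Planchon and Vega \cite{PV09}. The duality between \eqref{LT}
and inequalities with Schatten norms is well known, cf.\ \cite{LP93,FGL21}.

The reduction to sections is set up in Sec.~\ref{s:red}. In Sec.~\ref{s:upper} we
prove the upper bound and its spectral form, and compare them with what was known.
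The example of a homogeneous gas in Sec.~\ref{s:gas} shows that the constants are
optimal. Sec.~\ref{s:jellium} contains an application to the Hartree--Fock electron
gas, and Sec.~\ref{s:lower} deals with the lower bounds.

\section{Reduction to affine sections}\label{s:red}

We shall use two cases of the results of \cite[Secs.~2 and 3]{LW00}. First, let
$\mathcal G$ be a separable Hilbert space and $V(\cdot)$ a measurable family of
non-negative operators on $\mathcal G$ with $\tr V^2\in L^1(\R)$. Then, in
$L^2(\R;\mathcal G)$,
\begin{equation}\label{LW1}
\tr\Big(-\frac{\mathrm d^2}{\mathrm dt^2}-V\Big)_-^{3/2}
\le\frac3{16}\int_\R\tr V(t)^2\dd t .
\end{equation}
Second, if $a\in L^2_{\rm loc}(\R^k;\R^k)$ and $0\le V\in L^{2+k/2}(\R^k)$ is scalar,
then, in $L^2(\R^k;\C^q)$,
\begin{equation}\label{LW2}
\tr\big((-i\nabla+a)^2-V\big)_-^{2}\le q\,L^{\rm cl}_{2,k}\int_{\R^k}V^{2+k/2}\dd x .
\end{equation}

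For $1\le k<d$ let $\mathrm dE$ be the rotation invariant probability measure on the
set of $k$-dimensional linear subspaces $E\subset\R^d$, and let $\pi_E$ be the
orthogonal projection onto $E$. We write $\mathrm de$ for the invariant probability
measure on $\mathbb S^{d-1}$ and put
$$
\kappa_{d,k}=\frac{|\mathbb S^{k-1}|}{|\mathbb S^{d-1}|},\qquad|\mathbb S^0|=2 .
$$
Choose Borel representatives of the $u_j$ and set them equal to zero on the null set
where $\sum_jn_j|u_j|^2$ diverges. The series $\gamma(x,y)=\sum_jn_ju_j(x)u_j(y)^*$
then converges absolutely everywhere. For $z\in E^\perp$ define the section
$$
\gamma_{E,z}=\sum_jn_j\,|u_j(z+\cdot)\rangle\langle u_j(z+\cdot)|
\qquad\text{on }L^2(E;\C^q).
$$
For each $E$ and almost every $z$ this is a non-negative trace class operator with
the kernel $\gamma(z+s,z+s')$.

\begin{lemma}\label{l:slice}
For $1\le k<d$ we have, as an identity in $[0,\infty]$,
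\begin{equation}\label{slice}
\int\!\mathrm dE\int_{E^\perp}\tr\gamma_{E,z}^2\dd z=\kappa_{d,k}\,X_{d-k}(\gamma).
\end{equation}
\end{lemma}
\begin{proof}
The average over $E$ of the uniform probability measure on $\mathbb S^{d-1}\cap E$
is rotation invariant, so it equals $\mathrm de$. Hence polar coordinates give, for
any Borel function $f\ge0$,
\begin{equation}\label{polar}
\begin{split}
\int\!\mathrm dE\int_Ef(w)\dd w
&=|\mathbb S^{k-1}|\int_0^\infty\!\!\int f(re)\dd e\;r^{k-1}\dd r\\
&=\kappa_{d,k}\int_{\R^d}\frac{f(w)}{|w|^{d-k}}\dd w .
\end{split}
\end{equation}
Take $f(w)=\int_{\R^d}|\gamma(x,x+w)|^2\dd x$. By Tonelli's theorem
$\int_Ef(w)\dd w=\int_{E^\perp}\tr\gamma_{E,z}^2\dd z$, and \eqref{slice} follows.
\end{proof}

As in \cite{LW00}, the component of $A$ in a fixed direction can be gauged away. For
$e\in\mathbb S^{d-1}$ put
\begin{equation}\label{Te}
T_e=\sum_jn_j\|e\cdot\Pi u_j\|^2,\qquad\text{so that}\qquad
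\int T_e\dd e=\frac1d\,T_A(\gamma).
\end{equation}
The function $\phi(te+s)=\int_0^te\cdot A(t'e+s)\dd t'$ is defined for almost every
$s\in e^\perp$ and all $t\in\R$. Since $\nabla u_j\in L^1_{\rm loc}$, the $u_j$ have
representatives which are locally absolutely continuous on almost every line
parallel to $e$, and there
$-i\partial_t(\mathrm e^{i\phi}u_j)=\mathrm e^{i\phi}\,e\cdot\Pi u_j$. Consequently
the functions
\begin{equation}\label{vj}
v_j(t)=(\mathrm e^{i\phi}u_j)(te+\cdot)\in\mathcal G:=L^2(e^\perp;\C^q)
\end{equation}
belong to $H^1(\R;\mathcal G)$, are orthonormal in $L^2(\R;\mathcal G)$, and satisfy
$\sum_jn_j\|v_j'\|^2=T_e$.

\section{Upper bound on the Coulomb exchange energy}\label{s:upper}

In this section $d\ge2$ and
\begin{equation}\label{Cd}
C_d=\frac1{\kappa_{d,d-1}\sqrt{3d}}
=\sqrt{\frac{\pi}{3d}}\;\frac{\Gamma(\frac{d-1}2)}{\Gamma(\frac d2)} .
\end{equation}
In particular, $C_2=\pi/\sqrt6$ and $C_3=2/3$.

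\subsection{The kinetic energy estimate}

\begin{theorem}\label{t:upper}
For every $q$, every $A$ and every density matrix $\gamma$,
\begin{equation}\label{upper}
X_1(\gamma)\le C_d\;T_A(\gamma)^{1/2}\,(\tr\gamma^3)^{1/2}.
\end{equation}
The constant is optimal for each $q$, already for $A=0$.
\end{theorem}
\begin{proof}
The partial sums of the series defining $\gamma(x,y)$ converge pointwise, so by
Fatou's lemma we may assume that $\gamma$ has finite rank. Fix $e$ and define, with
the functions \eqref{vj},
$$
R(t)=\sum_jn_j|v_j(t)\rangle\langle v_j(t)|,\qquad I_e=\int_\R\tr R(t)^2\dd t .
$$
The function $\tr R$ is bounded, integrable and not identically zero, so
$0<I_e<\infty$. Also $T_e>0$. For $s>0$ let $h=-\mathrm d^2/\mathrm dt^2-sR$. In the
sense of forms $-h\le h_-$. H\"older's inequality for traces and \eqref{LW1}
therefore give
\begin{align*}
sI_e-T_e\le\sum_jn_j\langle v_j,h_-v_j\rangle
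&\le(\tr\gamma^3)^{1/3}\big(\tr h_-^{3/2}\big)^{2/3}\\
&\le(\tr\gamma^3)^{1/3}\Big(\frac3{16}\,s^2I_e\Big)^{2/3}.
\end{align*}
With $s=4T_e/I_e$ this becomes $3T_e\le(\tr\gamma^3)^{1/3}(3T_e^2/I_e)^{2/3}$, that
is,
\begin{equation}\label{oneD}
I_e^2\le\tfrac13\,T_e\tr\gamma^3 .
\end{equation}
For almost every $t$ the operator $R(t)$ is unitarily equivalent to the section
$\gamma_{e^\perp,te}$. Lemma~\ref{l:slice} with $k=d-1$, the Cauchy--Schwarz
inequality and \eqref{Te} now yield
$$
\kappa_{d,d-1}X_1(\gamma)=\int I_e\dd e
\le\Big(\frac{\tr\gamma^3}3\int T_e\dd e\Big)^{1/2}
=\Big(\frac{T_A(\gamma)\tr\gamma^3}{3d}\Big)^{1/2},
$$
which is \eqref{upper}. Optimality is proved in Sec.~\ref{s:gas}.
\end{proof}

\subsection{A Lieb--Thirring inequality for nonlocal potentials}

Let $W(x,y)=W(y,x)^*$ be a measurable kernel with values in the $q\times q$ matrices
such that
$$
[W]^2:=\iint|x-y|\,|W(x,y)|^2\dd x\dd y<\infty ,
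$$
and put $w[u]=\iint u(x)^*W(x,y)u(y)\dd x\dd y$. By the Cauchy--Schwarz inequality
and the rank one case of \eqref{upper}, this integral converges absolutely for
$u\in H^1_A$ and
$$
|w[u]|\le C_d^{1/2}\,[W]\;\|u\|^{3/2}\,\|\Pi u\|^{1/2}.
$$
Thus $w$ is infinitesimally form bounded, and the form $\|\Pi u\|^2-w[u]$ on $H^1_A$
defines a self-adjoint operator $\Pi^2-W$.

\begin{theorem}\label{t:nonlocal}
The negative spectrum of $\Pi^2-W$ is discrete and
\begin{equation}\label{nonlocal}
\tr(\Pi^2-W)_-^{3/2}\le\frac{3\sqrt3}{16}\,C_d\iint|x-y|\,|W(x,y)|^2\dd x\dd y .
\end{equation}
The constant is optimal for each $q$, already for $A=0$.
\end{theorem}
\begin{proof}
Let $u_1,\dots,u_N\in H^1_A$ be any orthonormal functions for which the numbers
$E_j=w[u_j]-\|\Pi u_j\|^2$ are positive. Put
$\gamma=\sum_jE_j^{1/2}|u_j\rangle\langle u_j|$, $S=\sum_jE_j^{3/2}=\tr\gamma^3$ and
$T=T_A(\gamma)$. By Theorem~\ref{t:upper},
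\begin{align*}
S+T=\iint\tr\big(W(x,y)\gamma(y,x)\big)\dd x\dd y
&\le[W]\,X_1(\gamma)^{1/2}\\
&\le[W]\,C_d^{1/2}(ST)^{1/4}.
\end{align*}
On the other hand, $S+T\ge4(S/3)^{3/4}T^{1/4}$ by the inequality of arithmetic and
geometric means. Hence $S\le\frac{3\sqrt3}{16}C_d[W]^2$. This bound does not depend
on $N$, so the spectral subspace of $(-\infty,-\varepsilon]$ is finite dimensional
for every $\varepsilon>0$. Taking eigenfunctions for the $u_j$ we get
\eqref{nonlocal}.

Conversely, suppose that $\tr(-\Delta-W)_-^{3/2}\le L[W]^2$ for all $W$. Given
$\gamma$ of finite rank, write $X=X_1(\gamma)$, $T=T_0(\gamma)$ and take
$W(x,y)=s\gamma(x,y)/|x-y|$. Then $[W]^2=s^2X$, and H\"older's inequality gives
$sX-T\le(\tr\gamma^3)^{1/3}(Ls^2X)^{2/3}$. The choice $s=4T/X$ yields \eqref{upper}
for $A=0$ with the constant $16L/(3\sqrt3)$, and Fatou's lemma extends this to all
$\gamma$. Since $C_d$ is optimal, $L\ge\frac{3\sqrt3}{16}C_d$.
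\end{proof}

\subsection{Comparison with known bounds}

Let $d=3$ and let $\gamma$ be a projection of rank $N$, that is, the density matrix
of a Slater determinant. Denote by $C_*$ the smallest constant such that
\begin{equation}\label{slater}
X_1(\gamma)\le C_*\sqrt{N\,T_0(\gamma)}
\end{equation}
for all such $\gamma$ and all $N$. The hydrogen inequality
$\int|x|^{-1}|\psi|^2\le\|\psi\|\,\|\nabla\psi\|$, applied to the kernel in one of its
variables, gives $C_*\le1$. Lewin, Lieb and Seiringer \cite{LLS22} proved
$\frac12X_1(\gamma)\le1.25\int\rho_\gamma^{4/3}$. Together with the Cauchy--Schwarz
inequality and the kinetic bound of \cite{RS26} this gives $C_*\le0.87\,q^{1/3}$.
The constant $1.25$ cannot be lowered below the one-particle value $1.092$
\cite{LO81}, and the kinetic constant cannot exceed $K_3$. Hence this route can never
give less than $0.72$.

Theorem~\ref{t:upper} and a single Gaussian orbital show that, for every $q$,
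$$
0.6514<\frac2{\sqrt{3\pi}}\le C_*\le\frac23 .
$$
The numerical solution of the Choquard--Pekar problem \cite{Mi75} raises the lower
bound to about $0.6588$. So, although the optimality in Theorem~\ref{t:upper} refers
to general density matrices, the constant is within about $1.2$ per cent of the best
one for Slater determinants. We do not determine $C_*$ itself.

\section{Example: a homogeneous gas}\label{s:gas}

Let $\lambda\in\{1,2\}$, $k=d-\lambda\ge1$ and $A=0$. Consider the momentum
distribution
$$
g(p)=(1-|p|^2)^{1-\lambda/2}\quad\text{for }|p|<1,\qquad
g(p)=0\quad\text{for }|p|\ge1 .
$$
For $\lambda=2$ it describes the free Fermi gas. Put
$\check g(y)=(2\pi)^{-d}\int g(p)\,\mathrm e^{ip\cdot y}\dd p$ and
$$
\varrho=\int g(p)\frac{\dd p}{(2\pi)^d},\qquad
\tau=\int|p|^2g(p)\frac{\dd p}{(2\pi)^d},\qquad
\xi=\int\frac{|\check g(y)|^2}{|y|^\lambda}\dd y .
$$
We localize the gas by setting $\gamma_L=\chi_L\,g(-i\nabla)\,\chi_L$ on
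$L^2(\R^d;\C^q)$, where $\chi_L(x)=\min\{1,(L+1-|x|)_+\}$. Let
$\nu_L=\|\chi_L\|^2$.

\begin{lemma}\label{l:gas}
Put $c_1=\frac14$, $c_2=\frac1{4\pi}$ and $\ell=c_\lambda L^{\rm cl}_{2,k}$. Then
\begin{equation}\label{gas}
\varrho=\frac{k+4}4\,\ell,\qquad\tau=\frac d4\,\ell,\qquad
\kappa_{d,k}\,\xi=c_\lambda\ell .
\end{equation}
Moreover, as $L\to\infty$ we have, for any $r\ge1$,
\begin{equation}\label{limits}
\frac{T_0(\gamma_L)}{\nu_L}\to q\tau,\qquad
\frac{X_\lambda(\gamma_L)}{\nu_L}\to q\xi,\qquad
\frac1{\nu_L}\int\rho_{\gamma_L}^r\dd x\to(q\varrho)^r .
\end{equation}
\end{lemma}
\begin{proof}
The restriction of $\check g$ to a $k$-dimensional subspace $E$ is the inverse
Fourier transform on $E$ of
$$
f(p)=\int_{E^\perp}g(p+\eta)\frac{\dd\eta}{(2\pi)^\lambda}=c_\lambda(1-|p|^2)_+ .
$$
Since $g$ is radial, it follows from \eqref{Lcl} that
$\varrho=c_\lambda L^{\rm cl}_{1,k}$ and
$\frac kd\tau=c_\lambda(L^{\rm cl}_{1,k}-L^{\rm cl}_{2,k})$. By \eqref{polar} and
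Plancherel's theorem, $\kappa_{d,k}\xi=\int_E|\check g|^2=c_\lambda^2L^{\rm cl}_{2,k}$.
As $L^{\rm cl}_{1,k}=\frac{k+4}4L^{\rm cl}_{2,k}$, this proves \eqref{gas}.

The operator $\gamma_L$ has the kernel $\chi_L(x)\check g(x-y)\chi_L(y)$ times the
unit matrix. Hence $\rho_{\gamma_L}=q\varrho\chi_L^2$,
$T_0(\gamma_L)=q\tau\nu_L+q\varrho\|\nabla\chi_L\|^2$, and
$$
\frac{X_\lambda(\gamma_L)}{\nu_L}=q\int\frac{|\check g(y)|^2}{|y|^\lambda}
\Big(\frac1{\nu_L}\int\chi_L(x)^2\chi_L(x+y)^2\dd x\Big)\dd y .
$$
The bracket is at most one and tends to one for each $y$. The layer where
$0<\chi_L<1$ has volume $o(\nu_L)$. These facts give \eqref{limits}.
\end{proof}

We can now finish the proof of Theorem~\ref{t:upper}. Let $\lambda=1$. The
eigenvalues of $\gamma_L$ are $n_j=\langle\chi_Lu_j,g(-i\nabla)\chi_Lu_j\rangle$ with
$\|\chi_Lu_j\|\le1$, so by Jensen's inequality
$n_j^3\le\langle\chi_Lu_j,g(-i\nabla)^3\chi_Lu_j\rangle$. Since $g^3=(1-|p|^2)g$ and
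$k=d-1$, summation gives
$$
\tr\gamma_L^3\le q\nu_L(\varrho-\tau)=\tfrac34\,q\ell\,\nu_L .
$$
Consequently,
$$
\liminf_{L\to\infty}\frac{X_1(\gamma_L)}{T_0(\gamma_L)^{1/2}(\tr\gamma_L^3)^{1/2}}
\ge\frac{\ell/(4\kappa_{d,d-1})}{(d\ell/4)^{1/2}(3\ell/4)^{1/2}}=C_d ,
$$
so the constants in Theorems~\ref{t:upper} and~\ref{t:nonlocal} cannot be lowered.

\section{Application to the electron gas}\label{s:jellium}

Let $\Omega\subset\R^3$ be a bounded open set and $\gamma$ a projection of rank $N$
with range in $H^1_0(\Omega;\C^2)$. Put $n=N/|\Omega|$ and $k_F=(3\pi^2n)^{1/3}$. In
atomic units the Hartree--Fock energy of jellium is
$$
\mathcal E(\gamma)=\frac12T_0(\gamma)
+\frac12\iint_{\Omega\times\Omega}\frac{(\rho_\gamma(x)-n)(\rho_\gamma(y)-n)}{|x-y|}
\dd x\dd y-\frac12X_1(\gamma).
$$
In the thermodynamic limit the paramagnetic Fermi gas has the energy
$\frac3{10}k_F^2-\frac3{4\pi}k_F$ per particle. Overhauser \cite{Ov62} showed that
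breaking its symmetry lowers the energy. Gontier, Hainzl and Lewin \cite{GHL19} proved
that the gain is exponentially small at high density. The next bound is weaker than
theirs in that limit, but it is explicit and covers metallic densities.

\begin{corollary}\label{c:jellium}
We always have $\mathcal E(\gamma)\ge-N/18$. If $k_F^2\ge5/27$, then
$$
\frac{\mathcal E(\gamma)}N\ge\frac3{10}\,k_F^2-\frac{k_F}{\sqrt{15}} .
$$
\end{corollary}
\begin{proof}
Let $t=T_0(\gamma)/N$. The middle term of $\mathcal E$ is non-negative, so
Theorem~\ref{t:upper} gives $\mathcal E(\gamma)/N\ge\frac12t-\frac13\sqrt t$. This
function has its minimum $-\frac1{18}$ at $t=\frac19$ and increases for
$t\ge\frac19$. The Berezin--Li--Yau inequality \cite{Be72,LY83} with two spin states
says that $t\ge\frac35k_F^2$, and $\frac35k_F^2\ge\frac19$ by assumption.
\end{proof}

The condition on $k_F$ holds for Wigner--Seitz radii $r_s\le4.45$, and
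$4\pi/(3\sqrt{15})<1.082$. In this whole range, therefore, no spin or charge density
wave can gain more than $8.2$ per cent of the exchange energy of the Fermi gas.

\section{Lower bounds on exchange integrals}\label{s:lower}

We turn to the second question. The results are stated first and proved in
Sec.~\ref{s:proofs}.

\subsection{The sharp inequality}

\begin{theorem}\label{t:lower}
Let $\lambda\in\{1,2\}$, $k=d-\lambda\ge1$ and $r=\frac{k+4}{k+2}$. For every $A$ and
every density matrix $\gamma$,
\begin{equation}\label{lower}
\Big(\int_{\R^d}\rho_\gamma^{\,r}\dd x\Big)^{1+k/2}
\le q\,B_{d,k}\;X_\lambda(\gamma)\,T_A(\gamma)^{k/2},
\end{equation}
where
$$
B_{d,k}=\kappa_{d,k}\,L^{\rm cl}_{2,k}\,\frac{(k+4)^2}{16}\Big(\frac{k+4}d\Big)^{k/2}.
$$
The constant is optimal for each $q$, already for $A=0$.
\end{theorem}

Since $B_{3,2}=\frac3{16\pi}$, the case $d=3$, $\lambda=1$ is \eqref{low1}.

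\subsection{Relation to the Thomas--Fermi functional}

For $\lambda=2$ we have $r=1+2/d$ and $\kappa_{d,d-2}=\frac{d-2}{2\pi}$, and
\eqref{Lcl} gives $B_{d,d-2}=\frac{d(d-2)}2K_d^{-d/2}$. It is convenient to put
$$
Y(\gamma)=\frac{d(d-2)}2\,X_2(\gamma).
$$
By \eqref{gas}, this normalization makes $Y$ equal to the kinetic energy for the free
Fermi gas. Theorem~\ref{t:lower} then takes the following form, which contains
\eqref{low2}.

\begin{corollary}\label{c:TF}
Let $d\ge3$. For every $A$ and every density matrix $\gamma$,
$$
T_A(\gamma)^{1-2/d}\;Y(\gamma)^{2/d}\ge
q^{-2/d}K_d\int_{\R^d}\rho_\gamma^{1+2/d}\dd x ,
$$
and the constant is optimal.
\end{corollary}

The Pauli principle plays no role here. It enters when $Y$ is compared with the
kinetic energy, which is a Hardy inequality for orthonormal systems.

\begin{theorem}\label{t:hardy}
Let $d\ge3$ and let $D_d$ be the smallest constant such that
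$Y(\gamma)\le D_d\,T_A(\gamma)$ for all $q$, all $A$ and all projections $\gamma$ of
finite rank. Then $1<D_d\le2/\sqrt3$.
\end{theorem}

For $d=3$ this gives $X_2(\gamma)\le0.77\,T_A(\gamma)$, whereas Hardy's inequality in
one variable gives the constant $4$.

\begin{remark}\label{r:LT}
{\rm By Corollary~\ref{c:TF}, the conjectured inequality \eqref{LTconj} holds for
every state with $Y(\gamma)\le T_0(\gamma)$. As the proof of $D_d>1$ shows, not all
fermionic states have this property, so the conjecture does not follow. Combining the
corollary with $D_d\le2/\sqrt3$ returns the constant $(3/4)^{1/d}K_d$ of \cite{RS26}.}
\end{remark}

\subsection{Proofs}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
Write $T=T_A(\gamma)$ and $X=X_\lambda(\gamma)$; we may assume $X<\infty$. Let
$V\ge0$ be a bounded Borel function in $L^{2+k/2}(\R^d)$ and fix a $k$-dimensional
subspace $E$. By Fubini's theorem, for almost every $z\in E^\perp$ the vector
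potential $a=\pi_EA(z+\cdot)$ lies in $L^2_{\rm loc}(E)$, and the functions
$u_j(z+\cdot)$ lie in $H^1_a(E)$ with the magnetic gradients
$(\pi_E\Pi u_j)(z+\cdot)$. Let $h=(-i\nabla+a)^2-V(z+\cdot)$ in $L^2(E;\C^q)$. Using
$-h\le h_-$ and \eqref{LW2} we obtain
\begin{align*}
\int_{z+E}\Big(V\rho_\gamma-\sum_jn_j|\pi_E\Pi u_j|^2\Big)
&\le\tr(\gamma_{E,z}h_-)\\
&\le\big(\tr\gamma_{E,z}^2\big)^{1/2}
\Big(qL^{\rm cl}_{2,k}\int_{z+E}V^{2+k/2}\Big)^{1/2}.
\end{align*}
Integrate over $z$ and $E$. The mean of $\pi_E$ is $k/d$ times the identity, so the
Cauchy--Schwarz inequality and Lemma~\ref{l:slice} give
\begin{equation}\label{dual}
\int_{\R^d}V\rho_\gamma\dd x-\frac kd\,T
\le\Big(q\,\kappa_{d,k}L^{\rm cl}_{2,k}\,X\int_{\R^d}V^{2+k/2}\dd x\Big)^{1/2}.
\end{equation}
For $M$ large the integral $J=\int_{\{\rho_\gamma\le M\}}\rho_\gamma^r$ is positive
and finite. Take $V=s\rho_\gamma^{r-1}$ on $\{\rho_\gamma\le M\}$ and $V=0$
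elsewhere, with $s=(k+4)T/(dJ)$. Since $(r-1)(2+k/2)=r$, the square of \eqref{dual}
reads
$$
\frac{16\,T^2}{d^2}\le q\,\kappa_{d,k}L^{\rm cl}_{2,k}\,XJ
\Big(\frac{(k+4)T}{dJ}\Big)^{2+k/2}.
$$
This is $J^{1+k/2}\le qB_{d,k}XT^{k/2}$, and $M\to\infty$ gives \eqref{lower}.

To prove optimality, insert $\gamma_L$ in \eqref{lower} and divide by
$\nu_L^{1+k/2}$. By Lemma~\ref{l:gas} the left-hand side tends to
$(q\varrho)^{2+k/2}$, and the right-hand side to
$$
q^{2+k/2}\,\frac{(k+4)^2}{16}\,\ell^2\Big(\frac{k+4}4\,\ell\Big)^{k/2}
=(q\varrho)^{2+k/2}.
$$
The two limits coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hardy}]
Let $\gamma$ be the projection onto the span of $u_1,\dots,u_N$. Fix $e$ and define
$\Psi(t):\C^N\to\mathcal G$ by $\Psi(t)c=\sum_jc_jv_j(t)$, with the functions
\eqref{vj}. Put $Q=\Psi^*\Psi$. The vector-valued inequality of Read and Schulz
\cite[Prop.~4]{RS26} states that every orthonormal family in $H^1(\R;\mathcal G)$
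satisfies $\sum_j\|v_j'\|^2\ge\frac{\pi^2}4\int\tr(\Psi\Psi^*)^3$. Thus
\begin{equation}\label{RS}
\frac{\pi^2}4\int_\R\tr Q^3\dd t\le T_e .
\end{equation}
The entries of $Q$ are in $H^1(\R)$, and so are those of its Hilbert transform $G$,
defined by the multiplier $-i\operatorname{sgn}\eta$. Both matrices are Hermitian.
The function $\tr(Q+iG)^3$ is integrable, and its Fourier transform vanishes on the
negative half-line, hence also at zero. Taking the real part we get Cotlar's
identity in the form $\int\tr QG^2=\frac13\int\tr Q^3$. By \eqref{RS},
\begin{equation}\label{half}
\begin{split}
\pi\int\tr QG'\dd t&=-2\pi\operatorname{Re}\int\tr\big((\Psi')^*\Psi G\big)\dd t\\
&\le2\pi\,T_e^{1/2}\Big(\int\tr QG^2\dd t\Big)^{1/2}\le\frac4{\sqrt3}\,T_e .
\end{split}
\end{equation}
Now introduce the non-negative function
$$
F(p)=\sum_{j,l}\Big|\int u_j(x)^*u_l(x)\,\mathrm e^{-ip\cdot x}\dd x\Big|^2
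=\iint|\gamma(x,y)|^2\,\mathrm e^{-ip\cdot(x-y)}\dd x\dd y .
$$
The gauge factor cancels in $Q$, so by Plancherel's theorem the left-hand side of
\eqref{half} equals $\frac12\int_\R|\eta|F(\eta e)\dd\eta$. Its mean over $e$ is
$$
\frac1{|\mathbb S^{d-1}|}\int_{\R^d}\frac{F(p)}{|p|^{d-2}}\dd p=(d-2)\,X_2(\gamma).
$$
Here we used that the Fourier transform of $|p|^{2-d}$ is
$(d-2)|\mathbb S^{d-1}|\,|x|^{-2}$. The identity is justified by writing $|p|^{2-d}$
as a positive superposition of Gaussians and applying Tonelli's theorem. Together
with \eqref{Te} we obtain $(d-2)X_2(\gamma)\le\frac4{\sqrt3\,d}T_A(\gamma)$, that is,
$D_d\le2/\sqrt3$.

For the lower bound take $A=0$, $q=1$ and
$u(x)=(2\pi)^{-d/4}\mathrm e^{-|x|^2/4}$. Then $\|\nabla u\|^2=d/4$ and
$X_2(|u\rangle\langle u|)=\frac1{2(d-2)}$, so $Y=T_0$ for this state. If $Y\le T_0$
held for all projections of rank one, then $u$ would maximize
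$X_2(|v\rangle\langle v|)/(\|v\|^2\|\nabla v\|^2)$ over $0\ne v\in H^1(\R^d)$. It
would therefore solve
$$
-\Delta u+\mu u=c\,\big(u^2*|x|^{-2}\big)\,u
$$
with some constants $\mu$ and $c$. This is impossible, because $u^2*|x|^{-2}$ is
bounded while $\Delta u/u=|x|^2/4-d/2$ is not. Hence $D_d>1$.
\end{proof}

\end{document}
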